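# Every planar dimer model is logarithmically correlated

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be the height function of the dimer model on any finite planar bipartite graph with any edge weights. We show that $\exp(\kappa\operatorname{Var}(h(x)-h(y)))$ satisfies Ptolemy's inequality, where $\kappa>0$ is an absolute constant. Consequently the covariance of $h$ at distinct points is exactly a constant times minus the logarithm of a metric. We also show that the joint Laplace transform of the heights at $m$ points agrees, up to a bounded factor, with that of a random walk indexed by a tree. Both results extend to Lipschitz random surfaces with convex potentials, such as square ice, under arbitrary boundary conditions.

## I. Statement of results.

A domino tiling is encoded by its **height function**. Propp and Stanley [18] studied the heights along the diagonal of an Aztec diamond of order $n$. They used barriers to prove a linear bound on the variance, and reported that the true order seemed to be $\log n$ or smaller. Johansson [10] established the logarithmic order by means of Krawtchouk polynomials. Here we show that logarithmic correlations are a feature of every region, every placement of barriers and every choice of weights.

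Let $\Gamma=(V,E)$ be a finite connected graph, with multiple edges allowed. Give each edge $e$, directed from $x$ to $y$, a log-concave weight $w_e:\mathbb Z\to[0,\infty)$ whose support is a finite interval. For $h:V\to\mathbb Z$ put
$$W(h)=\prod_{e=xy}w_e(h(y)-h(x)).$$
Call $h$ **admissible** if $W(h)>0$; we assume that such functions exist. A **random surface** is an admissible function, taken modulo additive constants and chosen with probability proportional to $W$.

Fix a positive integer $R$. A set of vertices is **narrow** if the difference of any two admissible functions varies by at most $R$ on it. The surface has **width $R$** if

- the two ends of every edge form a narrow set, and
- the cycles with narrow vertex sets span the cycle space of $\Gamma$ over $\mathbb F_2$.

The main examples follow. Boundary values are imposed by giving the boundary edges weights supported at one point.

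*Dimers ($R=1$).* Let $G$ be a connected plane bipartite graph with nonnegative edge weights, and let $M_0$ be a perfect matching of positive weight. A barrier is an edge of weight zero. Let $\Gamma$ be the dual graph. The height of a matching $M$ rises by $\mathbf 1_{e\in M}-\mathbf 1_{e\in M_0}$ when we cross $e$ with its black end on the left. This increment has at most two values, which are consecutive, so its weight is log-concave. Around a vertex of $G$, the difference of two height functions goes up at most once and down at most once, so the width is 1. Regions with holes are included.

*The six-vertex model with $a,b\le c$ ($R=2$).* Take a simply connected domain with any boundary condition. Subtract a reference height function and divide by 2. Add the two diagonals of each plaquette to $\Gamma$, with weights $(a/c,1,a/c)$ and $(b/c,1,b/c)$. This covers square ice and uniformly random alternating sign matrices.

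*Uniform $M$-Lipschitz functions ($R=4M$)* on a box in $\mathbb Z^\nu$, $\nu\ge2$, with any boundary values.

Put $\kappa=2^{-19}$ and
$$d(x,y)=\operatorname{Var}(h(x)-h(y)),\qquad D(x,y)=\exp\big(\kappa\, d(x,y)/R^2\big).$$

**Theorem 1:** For every random surface of width $R$ and any four vertices,
$$D(x_1,x_3)D(x_2,x_4)\le D(x_1,x_2)D(x_3,x_4)+D(x_1,x_4)D(x_2,x_3).\tag{1}$$

**Corollary:** Normalize $h(o)=0$ at any vertex $o$. There is a metric $\varrho$ on $V$ such that, for all $x\neq y$,
$$\operatorname{Cov}(h(x),h(y))=\frac{R^2}{2\kappa}\log\frac1{\varrho(x,y)} .$$

Indeed, this formula says that $\varrho(x,y)=D(x,y)/(D(x,o)D(y,o))$. The triangle inequality for $\varrho$ is then (1) with $x_4=o$.

A **tree-indexed walk** is a random function $Y$ on the nodes of a finite tree whose increments along the edges are independent, bounded and integer-valued. We write $\|\cdot\|$ for the $\ell^1$ norm.

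**Theorem 2:** For every random surface of width $R$ and any vertices $x_1,\dots,x_m$, there are a tree-indexed walk $Y$ and nodes $t_1,\dots,t_m$ such that, for every $K>0$,
$$\Big|\log\mathbb E\,e^{\sum\zeta_ih(x_i)}-\log\mathbb E\,e^{\sum\zeta_iY(t_i)}\Big|\le C(m,K)$$
for all $\zeta\in\mathbb C^m$ with $\sum\zeta_i=0$, $R\|\operatorname{Re}\zeta\|\le K$ and $R\|\operatorname{Im}\zeta\|\le1/5$. Neither expectation vanishes on this set, and the logarithms are the continuous branches that vanish at $\zeta=0$. The constant depends only on $m$ and $K$.

Five remarks:

(1) Neither theorem involves the size of the graph, its weights or its boundary. By Cauchy's estimates, all joint cumulants of order $r$ of the height differences agree with those of $Y$ to within $C(m,r)R^r$, however large the cumulants are.

(2) We shall see that $d$ satisfies the triangle inequality. Theorem 1 then says that $d$ is strongly hyperbolic in the sense of Nica and Špakula [16]. In particular, the two largest of the sums $d_{12}+d_{34}$, $d_{13}+d_{24}$, $d_{14}+d_{23}$ differ by at most $R^2\kappa^{-1}\log2$, where $d_{ij}=d(x_i,x_j)$. The theorem has content when variances are large, and we have not optimized $\kappa$.

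(3) When dimer heights converge to the Gaussian free field, $d(x,y)$ behaves like $\pi^{-2}\log|x-y|$ in a conformal coordinate. Thus (1) is an exact finite version of Ptolemy's inequality in the plane. For four collinear points, Ptolemy's relation is the smallest nontrivial case of the determinant identity behind the barrier theorem of [18]. The approximate branching structure of the free field is well known; see [3].

(4) Neither hypothesis can be dropped. On a cycle of length $4n$ with increments in $\{-1,0,1\}$, four equally spaced points violate (1) for large $n$. In the six-vertex model with $c=0$ and free boundary, $d$ is a multiple of the $\ell^1$ distance, and the corners of a large square violate (1).

(5) Convergence to the free field is known for dimers on special domains and periodic graphs [11, 13], under geometric hypotheses on the graph [2, 5], and for a large class of lozenge-tiled polygons [9]. For the six-vertex model see [1, 7, 17], and for general convex potentials at slope zero see [14]. Where they apply, the convergence theorems identify the limit, which ours do not. They depend on solvability, symmetry or regularity assumptions. For arbitrary regions the classical tool is the concentration inequality of Cohn, Elkies and Propp [6], which gives a linear bound on the variance. We know of no earlier form of Theorem 1 or Theorem 2 for general planar graphs.

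Our proof superimposes two copies of the surface. The rule for cutting edges below comes from Sheffield's cluster swapping [19, Chapter 8], and for dimers it plays the role of the double-dimer loops (see [12]). The new step is to condition on the place where three given vertices are separated from one another, and to show that this changes the logarithm of the Laplace transform by a bounded amount.

## II. Preliminaries for the proof.

By shrinking supports we may assume, without changing $W$, that each $w_e$ is supported on an interval of length at most $R$. Log-concavity has two consequences.

(a) Among pairs $(n,n')$ with a given sum, $w_e(n)w_e(n')$ is a nonincreasing function of $|n-n'|$.

(b) The ratio of two translates of $w_e$ is monotone on their common support.

By (a), $W(h\vee g)W(h\wedge g)\ge W(h)W(g)$. The FKG inequality [8] says that under this lattice condition increasing functions are nonnegatively correlated. Hence, for all $x,y,o$,
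$$\operatorname{Cov}\big(h(x)-h(o),\,h(y)-h(o)\big)\ge0.\tag{2}$$
This is the triangle inequality for $d$.

**Two copies.** Put $L=4R$. Consider pairs $(h,g)$ of admissible functions, where $(h,g)$ is identified with $(h+i,g+j)$ whenever $i\equiv j\pmod L$. Choose a class with probability proportional to $W(h)W(g)$. Modulo constants, $h$ and $g$ are independent copies of the surface. Their difference $H=h-g$ is defined up to adding a multiple of $L$.

For an edge $e=xy$ and a **level** $k\in L\mathbb Z$, put
$$A_e=w_e(h(y)-h(x))\,w_e(g(y)-g(x)),$$
$$B_{e,k}=w_e(h(y)-g(x)-k)\,w_e(g(y)+k-h(x)).$$
Write $r=H(x)-k$ and $r'=H(y)-k$. The two arguments in $A_e$ have the same sum as the two in $B_{e,k}$. Their differences are $r'-r$ and $r'+r$ respectively. So $B_{e,k}>0$ forces $|r|,|r'|\le R$, which can happen for at most one level.

Given $(h,g)$, declare $e$ to be **cut at level $k$** with probability $\min(1,B_{e,k}/A_e)$, independently for different edges. A **cluster** is a connected component of the graph of uncut edges. We record three facts.

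(C1) At both ends of an edge cut at level $k$, we have $|H-k|\le R$.

(C2) On each cluster, $H$ takes its values in an interval $[jL,(j+1)L]$. Indeed, if $rr'\le0$ then $B_{e,k}\ge A_e$ by (a), and $e$ is cut with probability 1.

(C3) Cut edges on the same narrow cycle have the same level. By (C1), their levels differ by at most $3R<L$.

Let $Q$ be the graph obtained from $\Gamma$ by contracting each cluster to a point. Its edges are the cut edges.

**Lemma 1:** All edges of a cycle of $Q$ have the same level.

Proof: Lift the cycle to a cycle of $\Gamma$ by inserting uncut edges, and write the lift as a sum of narrow cycles $C_i$. The cut edges of each $C_i$ form an even subgraph of $Q$, and by (C3) they have a single level. Sum these subgraphs over the $i$ belonging to level $k$. The result is the set of level-$k$ edges of the original cycle, so that set is an even subgraph. An even subgraph of a cycle is empty or is the whole cycle. $\Box$

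**The junction.** Discard the loops of $Q$. The blocks of $Q$ are the classes of edges under the relation of being equal or lying on a common cycle. Joining each block to the clusters it contains gives a tree, whose nodes are the clusters and the blocks.

Fix vertices $x_1,x_2,x_3$, not necessarily distinct. The three clusters containing them have a unique median in this tree, which is either a cluster or a block. The **junction** $J\subseteq V$ is that cluster, or the union of the clusters in that block. It is connected. The components of $\Gamma-J$ are called **pieces**.

**Lemma 2:**

(i) No piece contains $x_i$ for two of the indices $i=1,2,3$.

(ii) All edges joining a piece $S$ to $J$ are cut, end in the same cluster of $J$, and have the same level $k_S$.

(iii) Define $k(x)=k_S$ for $x\in S$, and $k(x)=H(x)$ for $x\in J$. The function $k$ takes its values in an interval of length $2L$.

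(iv) Any other configuration with the same values of $h,g$ on $J$, and the same cut edges among those meeting $J$, also has junction $J$.

Proof: Each piece lies in one branch of the tree at the median, which gives (i).

The edges leaving $J$ are cut because $J$ is a union of clusters. A piece attached to two clusters of a block would enlarge that block. Two edges from $S$ to the same cluster lie on a common cycle of $Q$, so Lemma 1 completes (ii).

If $J$ is a cluster, (iii) follows from (C1) and (C2). If $J$ comes from a block, the edges of the block have a common level $k_0$ by Lemma 1. Each cluster of the block then has a vertex with $|H-k_0|\le R$. By (C2), $|H-k_0|\le L$ throughout $J$, and by (C1) every $k_S$ lies in $\{k_0-L,k_0,k_0+L\}$.

For (iv), the two configurations have the same clusters in $J$ and the same edges between them. Each component of $\Gamma-J$ is attached to the same single cluster in both. If $J$ is a cluster, it is the median exactly when (i) holds. If $J$ comes from a block, this remains a block. It is the median exactly when $x_1,x_2,x_3$ lie in, or in pieces attached to, three different clusters of $J$. These conditions are unchanged. $\Box$

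From now on we represent $(h,g)$ so that $h=0$ and $0\le g<L$ at the first vertex of $J$, in some fixed ordering of $V$. For a piece $S$, let $\Gamma_S$ be the graph obtained by contracting $V\setminus S$ to one vertex $\partial$ and deleting loops.

**Lemma 3:** On an enlarged probability space there is a random variable $\omega$, with finitely many values, that determines $J$, $k$ and $h|_J$, and has the following properties. Given $\omega$:

(i) $h$ and $g+k$ are independent and identically distributed;

(ii) the restrictions of $h$ to different pieces are independent;

(iii) the restriction of $h$ to a piece $S$, extended by $h(\partial)=0$, is a random surface of width $R$ on $\Gamma_S$.

Proof: First condition on $J$, on the values of $h,g$ on $J$, and on which edges meeting $J$ are cut. By (C1) this determines $k$. By Lemma 2(iv), the conditional weight of the remaining data is a product over edges, with no further constraint. An edge inside a piece contributes $A_e$ after we sum over whether it is cut.

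Now let $e$ go from $x\in S$ to $y\in J$; reversing an edge only reflects its weight. Put $s=h(x)$ and $t=g(x)+k_S$, and define
$$p(n)=w_e(h(y)-n),\qquad q(n)=w_e(g(y)+k_S-n).$$
The edge contributes
$$\min(A_e,B_{e,k_S})=\min\big(p(s)q(t),\,p(t)q(s)\big)=\int_0^\infty f_u(s)f_u(t)\,du,$$
where $f_u(n)=q(n)\,\mathbf 1[p(n)>uq(n)]$. By (b), $f_u$ is the restriction of $q$ to an interval contained in the support of $p$. In particular it is log-concave, and only finitely many functions $f_u$ occur.

Independently for each such edge, choose $u$ with density proportional to $f_u(s)f_u(t)$ and write $f_e=f_u$. Let $\omega$ consist of these functions together with the data already conditioned on. Given $\omega$, the weight is
$$\prod_S W_S(h)\,W_S(g+k),$$
where $W_S$ is the product of the original weights inside $S$ and the factors $f_e$ on the edges leaving $S$. Since $g+k=h$ on $J$, this proves (i) and (ii).

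It remains to check the width. Fix an admissible function on each piece other than $S$, and use $h|_J$ on $J$. Because $f_e$ vanishes wherever $p$ does, these values extend every admissible function on $S$ to an admissible function on $\Gamma$. So the difference of two admissible functions on $S$, extended by zero, is a difference of admissible functions on $\Gamma$. Narrow sets therefore have narrow images in $\Gamma_S$. Finally, $V\setminus S$ is connected, so the images of the narrow cycles span the cycle space of $\Gamma_S$. Each image is an edge-disjoint union of narrow cycles. $\Box$

## III. Restatement in terms of Laplace transforms.

For $\zeta:V\to\mathbb C$ with $\sum_x\zeta(x)=0$, write $\langle\zeta,h\rangle=\sum_x\zeta(x)h(x)$ and
$$Z(\zeta)=\mathbb E\,e^{\langle\zeta,h\rangle},\qquad Z_\omega(\zeta)=\mathbb E\big[e^{\langle\zeta,h\rangle}\mid\omega\big].$$
Let $\mathcal T$ be the convex domain of all such $\zeta$ with $L\|\operatorname{Im}\zeta\|<1$.

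**Lemma 4:** Neither $Z$ nor $Z_\omega$ vanishes on $\mathcal T$. The holomorphic function $F_\omega=\log(Z_\omega/Z)$, normalized by $F_\omega(0)=0$, satisfies
$$\mathbb E\,e^{2\operatorname{Re}F_\omega(\zeta)}\le2e^{L\|\operatorname{Re}\zeta\|}\qquad(\zeta\in\mathcal T).\tag{3}$$

Proof: The two copies are independent modulo constants. Using this and then Lemma 3(i), we get
$$|Z(\zeta)|^2=\mathbb E\,e^{\langle\zeta,h\rangle+\langle\bar\zeta,g\rangle}=\mathbb E\big[|Z_\omega(\zeta)|^2e^{-\langle\bar\zeta,k\rangle}\big].$$
By Lemma 2(iii), $|\langle\eta,k\rangle|\le L\|\eta\|$ for every real $\eta$ with sum zero. Take real parts and use $\cos1>1/2$:
$$|Z(\zeta)|^2\ge\tfrac12e^{-L\|\operatorname{Re}\zeta\|}\,\mathbb E|Z_\omega(\zeta)|^2.\tag{4}$$

With positive probability $H$ is a constant congruent to $2R$ modulo $L$. In that case no edge is cut, $J=V$, and $Z_\omega(\zeta)=e^{\langle\zeta,h\rangle}\ne0$. So (4) shows that $Z(\zeta)\neq0$. This conclusion holds for every surface of width $R$.

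By Lemma 3,
$$Z_\omega(\zeta)=\exp\Big(\sum_{x\in J}\zeta(x)h(x)\Big)\prod_S Z_S(\zeta_S).\tag{5}$$
Here $Z_S$ is the transform of the surface on $\Gamma_S$, and $\zeta_S$ equals $\zeta$ on $S$ and $\sum_{x\notin S}\zeta(x)$ at $\partial$. The real and imaginary parts of $\zeta_S$ have norms no larger than those of $\zeta$. So no factor in (5) vanishes, and (3) follows from (4). $\Box$

Inequality (3) bounds $\operatorname{Re}F_\omega$ only from above. But $\operatorname{Re}F_\omega$ is harmonic and vanishes at the origin, so this gives control in both directions. Put $\delta=d/L^2$, and let $\delta_\omega(x,y)$ be the conditional variance of $(h(x)-h(y))/L$ given $\omega$.

**Lemma 5:** For any vertices $x,y$,
$$\mathbb E\exp\big(|\delta_\omega(x,y)-\delta(x,y)|/32\big)\le8.$$

Proof: Let $\Delta=\delta_\omega(x,y)-\delta(x,y)$ and $f(t)=F_\omega\big(t(\mathbf 1_x-\mathbf 1_y)/L\big)$. This function is holomorphic for $|t|<1/2$ and has real Taylor coefficients, with $f(0)=0$ and $f''(0)=\Delta$. Hence
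$$\pm\frac{\Delta}{32}=\frac1{2\pi}\int_0^{2\pi}(1\pm\cos2\phi)\;2\operatorname{Re}f(e^{i\phi}/4)\,d\phi.$$
By (3), $\mathbb E\,e^{2\operatorname{Re}f(t)}\le2e^{1/2}<4$ when $|t|=1/4$. Each of $(1\pm\cos2\phi)/2\pi$ is a probability density, so Jensen's inequality gives $\mathbb E\,e^{\pm\Delta/32}\le4$. Add the two bounds. $\Box$

## IV. Completion of proofs.

Proof of Theorem 1: Write $\delta_{ij}=\delta(x_i,x_j)$ and
$$P_1=\delta_{12}+\delta_{34},\qquad P_2=\delta_{13}+\delta_{24},\qquad P_3=\delta_{14}+\delta_{23}.$$
Relabel the vertices so that $P_1\le P_2\le P_3$. With $\lambda=16\kappa=2^{-15}$, it suffices to show that
$$e^{\lambda P_3}\le e^{\lambda P_1}+e^{\lambda P_2}.\tag{6}$$
Put $\alpha=P_3-P_1$ and $\beta=P_3-P_2$. We will show that $\beta$ is exponentially small in $\alpha$.

Form the junction of $x_1,x_2,x_3$, and define $P_i^\omega$ using $\delta_\omega$ in place of $\delta$. Let $N$ be the largest of the six numbers $|\delta_\omega(x_i,x_j)-\delta_{ij}|$. Then $|P_i^\omega-P_i|\le2N$, and Lemma 5 gives
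$$\mathbb E\,e^{N/32}\le48.\tag{7}$$

Given $\omega$, heights in $J$ are deterministic and heights in different pieces are independent. By Lemma 2(i), there are two cases.

- The vertex $x_4$ shares a piece with none of $x_1,x_2,x_3$. Then the four heights are independent, and $P_1^\omega=P_2^\omega=P_3^\omega$.
- The vertex $x_4$ shares a piece with exactly one $x_j$. Then the two sums that do not pair $x_j$ with $x_4$ both equal the sum of the four conditional variances, divided by $L^2$. The third sum falls short of this by $2\operatorname{Cov}(h(x_j),h(x_4)\mid\omega)/L^2$. This covariance is nonnegative, by (2) applied to $\Gamma_S$ with $o=\partial$.

In both cases the two largest of the $P_i^\omega$ are equal. Therefore $\beta\le4N$ for every $\omega$.

Let $\mathcal G$ be the event that $x_3$ and $x_4$ lie in the same piece. On $\mathcal G$ we have $P_2^\omega=P_3^\omega$ and $k(x_3)=k(x_4)$. Off $\mathcal G$, the sum $P_1^\omega$ equals $P_2^\omega$ or $P_3^\omega$. So off $\mathcal G$ we have $\alpha-\beta\le4N$, and hence $\alpha\le8N$.

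Now compute $\beta$ using the two copies:
$$\beta=\frac2{L^2}\operatorname{Cov}\big(h(x_1)-h(x_2),\,h(x_3)-h(x_4)\big)=\frac1{L^2}\,\mathbb E\big[(H(x_1)-H(x_2))(H(x_3)-H(x_4))\big].$$
Given $\omega$, the function $H-k$ is the difference of two independent, identically distributed functions. Therefore
$$\beta=\mathbb E\Big[P_3^\omega-P_2^\omega+\frac{(k(x_1)-k(x_2))(k(x_3)-k(x_4))}{L^2}\Big].$$
The integrand vanishes on $\mathcal G$. Elsewhere it is at most $\beta+4N+4\le8N+4$, by Lemma 2(iii). We have
$$8N+4\le512\,e^{N/64},\qquad \mathbf 1[\alpha\le8N]\le e^{N/64-\alpha/512}.$$
So (7) gives
$$\beta\le512\cdot48\,e^{-\alpha/512}\le2^{15}e^{-\alpha/512}.$$
Thus $1-e^{-\lambda\beta}\le\lambda\beta\le e^{-\lambda\alpha}$. Multiplying by $e^{\lambda P_3}$ gives (6). $\Box$

Proof of Theorem 2: We may assume that the $x_i$ are distinct, and we use induction on $m$. The case $m=1$ is trivial. For $m=2$, take a single edge with increment $h(x_2)-h(x_1)$; the transform does not vanish, by Lemma 4.

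Let $m\ge3$, and form the junction of $x_1,x_2,x_3$. Regard $G_\omega(z)=F_\omega(z/L)$ as a function of the $m$ coordinates at $x_1,\dots,x_m$, on the fixed convex domain
$$U=\Big\{z\in\mathbb C^m:\ \sum z_i=0,\ \|\operatorname{Im}z\|<1\Big\}.$$
By (3),
$$\mathbb E\int_U\big|e^{G_\omega(z)}\big|^2e^{-2\|\operatorname{Re}z\|}\,dz\le2\int_Ue^{-\|\operatorname{Re}z\|}\,dz=:C_m<\infty.$$
Fix a value of $\omega$ for which the integral on the left is at most $C_m$.

The mean value inequality for $|e^{G_\omega}|^2$ bounds $\operatorname{Re}G_\omega$ from above on each compact subset of $U$. Since $G_\omega(0)=0$, Harnack's inequality then bounds $|\operatorname{Re}G_\omega|$ on compact subsets, and the Cauchy–Riemann equations bound $|\operatorname{Im}G_\omega|$. All these bounds depend only on $m$ and the compact set. Taking the set where $\|\operatorname{Re}z\|\le4K$ and $\|\operatorname{Im}z\|\le4/5$, we obtain
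$$|\log Z-\log Z_\omega|\le C'(m,K)$$
throughout the range in the theorem.

Now use (5). By Lemma 2(i), each piece $S$ contains at most $m-2$ of the marked vertices. Together with $\partial$, it therefore has at most $m-1$ marks. If $S$ contains a marked vertex, the induction hypothesis gives a tree-indexed walk approximating $Z_S(\zeta_S)$; otherwise $Z_S(\zeta_S)=1$.

Take these walks to be independent, and glue their trees together at the nodes assigned to $\partial$. For each $x_i\in J$, attach to the common node an edge with the constant increment $h(x_i)$. At most $m$ pieces contribute errors, so the resulting walk has the required property. $\Box$

## V. Probabilistic applications.

First we determine all finite-dimensional scaling limits in which the normalization diverges. **Brownian motion indexed by a tree** with given edge lengths is the function whose edge increments are independent centered Gaussians, with variances equal to the lengths.

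**Theorem 3:** Consider a sequence of surfaces $h_n$ of width $R$, each with $m$ marked vertices $x_1,\dots,x_m$. Suppose that $\sigma_n\to\infty$ and that $d_n(x_i,x_j)/\sigma_n^2\to\tau_{ij}$ for all $i,j$. Then $\tau_{ij}$ is the distance between nodes $t_i,t_j$ of some tree with nonnegative edge lengths. The variables $h_n(x_i)-h_n(x_j)$, centered and divided by $\sigma_n$, converge jointly to the increments of Brownian motion indexed by this tree.

Proof: By (2), $\tau$ satisfies the triangle inequality. By Theorem 1, the two largest of the three sums in remark (2) are equal for $\tau$. Buneman's theorem [4] says that a finite pseudometric with this property is realized by nodes of a tree.

For the Gaussian limit we use a theorem of Michelen and Sahasrabudhe [15, Theorem 1.4]. Suppose that a random variable in $\{0,\dots,n\}$ has standard deviation $\sigma$, and that its generating polynomial has no nonzero root with $|\arg z|<\epsilon$. Then its standardized distribution function differs from the normal one by $O(1/(\epsilon\sigma))$, uniformly.

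Let $\eta\neq0$ be an integer vector with sum zero. By Lemma 4, a translate of $\sum\eta_ih_n(x_i)$ satisfies this hypothesis with $\epsilon=1/(L\|\eta\|)$. Its variance divided by $\sigma_n^2$ tends to $-\frac12\sum_{i,j}\eta_i\eta_j\tau_{ij}$. After centering and division by $\sigma_n$, it therefore converges to a normal variable with that variance, which may be zero. The laws are tight and rational directions are dense, so the Cramér–Wold argument gives joint convergence. $\Box$

Every tree arises in this way, since $\Gamma$ may itself be a long subdivision of a tree.

Propp and Stanley asked both about the variance of heights and about correlations between their increments. In any region, the first controls the second.

**Theorem 4:** For any edges $xy$ and $zw$ of a surface of width $R$,
$$\big|\operatorname{Cov}(h(x)-h(y),\,h(z)-h(w))\big|\le\frac{R^2}{\kappa}\exp\big(-2\kappa\,d(x,z)/R^2\big).$$

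Proof: Put $P=D(x,z)D(y,w)$ and $P'=D(x,w)D(y,z)$. The left side equals $(R^2/2\kappa)\,|\log(P/P')|$. By (1),
$$|\log(P/P')|\le\frac{D(x,y)D(z,w)}{\min(P,P')}.$$
Along an edge $d\le R^2/4$. So the numerator is at most $e^{\kappa/2}$, and by the triangle inequality the denominator is at least $e^{-\kappa/2}D(x,z)^2$. Since $e^\kappa<2$, the result follows. $\Box$

Finally, in the presence of translation invariance, $D$ itself satisfies the triangle inequality.

**Theorem 5:** On $\mathbb Z^\nu$, $\nu\ge2$, give the nearest-neighbor edges translation-invariant log-concave weights supported on intervals of length at most $r$, where $r\ge1$, and put $R=2r$. Let $\mu$ be a translation-invariant, tail-trivial Gibbs measure for the increments, of any slope. Write $v(x)=d(0,x)$ and $D(x)=D(0,x)$. Then
$$D(x+y)\le D(x)+D(y).$$
In particular, $v(x)\le R^2\big(\kappa^{-1}\log\|x\|+\tfrac14\big)$ for $x\neq0$.

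Proof: Given the increments outside a box, the law inside is a surface of width $R$. As the box grows, backward martingale convergence and tail triviality show that the conditional variances converge to $d$. So (1) and (2) hold for $\mu$.

Put $b_z(x)=v(z+x)-v(z)$, so that $|b_z(x)|\le v(x)$. We have
$$v(z+x+y)-v(z+x)-v(z+y)+v(z)=2\operatorname{Cov}\big(h(z+x+y)-h(z+y),\,h(y)-h(0)\big),$$
and this tends to zero as $z\to\infty$, by tail triviality. Hence every pointwise limit $b$ of functions $b_z$ with $z\to\infty$ is additive. Apply (1) to $0,x,x+y,-z$, divide by $D(z+x)$, and pass to the limit:
$$D(x+y)\le D(x)\,e^{\kappa b(y)/R^2}+D(y)\,e^{-\kappa b(x)/R^2}.\tag{8}$$

Let $u$ be a coordinate vector. Since $v$ is even, $b_{-z-u}(u)=-b_z(u)$. The complement of a large box is connected, and there $b_z(u)$ changes by $o(1)$ between neighbors. Following a path from $z$ to $-z-u$ outside ever larger boxes, we find a limit $b$ with $b(u)=0$. For this $b$, inequality (8) gives $D(nu)\le nD(u)$, so $v(nu)=O(\log n)$.

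Every limit $b$ satisfies $n|b(u)|\le v(nu)$, and therefore vanishes on all coordinate vectors. So $b=0$, and (8) is the first assertion. The second follows by iteration, since $D(u)\le e^{\kappa/4}$. $\Box$

## VI. Open problems.

What is the best value of $\kappa$ for dimers? Take one black and one white vertex joined by four edges of equal weight. The four faces have $d=3/16$ when adjacent and $d=1/4$ when opposite, so $\kappa\le8\log2$. A combinatorial proof of (1) with a constant of this order would be very welcome.

Our argument needs bounded increments, since it needs the levels at the junction to lie in a bounded interval. Does (1) hold, with a constant depending on the temperature, for the discrete Gaussian and solid-on-solid models on $\mathbb Z^2$ with arbitrary boundary values? The same question arises for the six-vertex model with $a=b=1$ and $0<c<1$, where the diagonal weights are not log-concave.

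Theorem 2 compares transforms. Can the height differences and the tree-indexed walk be coupled so that their expected distance is bounded in terms of $m$ and $R$?

Finally, the Corollary attaches a metric space to every weighted planar bipartite graph, but does not identify it. It would be interesting to describe this space when the edge weights on the square lattice are independent and random.
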